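# Twisted characters and Whittaker spaces for all nilpotent orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be an admissible representation of finite length of a reductive $p$-adic group, not necessarily connected. Rodier's theorem and its twisted analogues interpret leading coefficients in germ expansions of the character of $\pi$ by means of Whittaker spaces. We interpret every coefficient, at every semisimple element $s$, for every $p$. Each generalized Whittaker space carries natural projections $P_n$ of finite rank which increase to the identity. For large $n$ the trace of $sP_n$ is a polynomial in $q^n$, whose constant term is the germ coefficient times an explicit determinant. We deduce that at the identity all coefficients are $p$-adic integers. We also decide when the Whittaker space is an admissible representation of the centralizer, and compute its character in that case.

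&nbsp;

Let $\sigma$ be the involution of $\mathrm{GL}(r,E)$ which defines a quasisplit unitary group. For $p\ne2$, Flicker [F] proved that the coefficient of the regular orbit in the germ of a $\sigma$-twisted character is the Whittaker multiplicity. With his normalization, this multiplicity is the trace of $\sigma$ on the Whittaker space. Konno [K] and Varma [V2] treat other groups and other leading coefficients.

Our main result is the formula
$$\operatorname{Tr}(s\,|\,W_f(\pi))=\Delta(s)\,c_{\mathcal O_f}(\pi,s).$$
Here $s$ is any semisimple element, in any component of the group, and $f$ is any nilpotent element fixed by $s$. The space $W_f(\pi)$ is the generalized Whittaker space, $c_{\mathcal O_f}(\pi,s)$ is the germ coefficient, and $\Delta(s)$ is an explicit positive number. The element $s$ need not be compact, and the orbit of $f$ need not be maximal. If $W_f(\pi)$ is finite dimensional, Tr is the usual trace. In general it is the constant term of a Hilbert polynomial, all of whose coefficients we compute.

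Section 1 contains the definitions and statements. Section 2 applies them to basechange for unitary groups. Section 3 compares them with earlier work. In Section 4 we construct the projections, and in Section 5 we compute their twisted traces. The Appendix, Section 6, identifies Tr with the constant term of an ordinary character whenever the Whittaker space is admissible.

## 1. Whittaker spaces and characters

Let $F$ be a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field of $q$ elements. Let $\psi\neq1$ be a character of $F$. Let $G$ be the group of $F$-points of a linear algebraic group with reductive identity component. An automorphism $\sigma$ of finite order of a connected group $G^0$ is included on taking $G=G^0\rtimes\langle\sigma\rangle$. Fix a nondegenerate $G$-invariant symmetric form $\langle\,,\rangle$ on the Lie algebra $\mathfrak g$. We write $g\cdot X$ for $\mathrm{Ad}(g)X$.

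Let $s\in G$ be semisimple, and let $M$ be the group of $F$-points of its connected centralizer. Then $\mathfrak g=\mathfrak m\oplus\mathfrak q$, where $\mathfrak q=(1-s)\mathfrak g$. A symplectic $F$-manifold has a *Liouville measure*, selfdual with respect to $\psi$ on each tangent space. On a nilpotent $M$-orbit $\mathcal O\subset\mathfrak m$, with its form $\langle\xi,[X,Y]\rangle$, we denote it by $\mu_{\mathcal O}$. It is finite on compact subsets of $\mathfrak m$ [Ra].

Let $\pi$ be admissible of finite length. By Harish-Chandra [HC] and Clozel ([C], Theorems 1 and 3), its character $\chi_\pi$ is locally integrable, and there are unique complex numbers $c_{\mathcal O}(\pi,s)$ with
$$\chi_\pi(se^X)=\sum_{\mathcal O}c_{\mathcal O}(\pi,s)\,\widehat\mu_{\mathcal O}(X)\tag{1.1}$$
for regular $X\in\mathfrak m$ near $0$. Here $\widehat\mu_{\mathcal O}$ is the locally integrable function representing $\int_{\mathcal O}\psi(\langle\xi,X\rangle)d\mu_{\mathcal O}(\xi)$. Denote by $\mathrm{WF}(\pi)\subset\mathfrak g$ the union of the closures, in the $p$-adic topology, of the orbits with $c_{\mathcal O}(\pi,1)\ne0$.

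Let $(f^+,h,f)$ be an $\mathfrak{sl}_2$-triple in $\mathfrak g$, with $[h,f]=-2f$. We allow $f=0$. Let $L$ be its centralizer in $G$, and $\lambda$ the cocharacter defined by $h$. Thus $\mathfrak g=\bigoplus\mathfrak g_i$, where $\lambda(t)$ acts on $\mathfrak g_i$ by $t^i$. Put
$$\mathfrak u=\mathfrak g_{\ge2},\quad U=\exp\mathfrak u,\quad N=\exp\mathfrak g_{\ge1},\quad\theta(e^X)=\psi(\langle f,X\rangle)\quad(X\in\mathfrak u).$$
The group $LN$ preserves the character $\theta$ and the Haar measure of $U$. The form $(X,Y)=\langle f,[X,Y]\rangle$ on $\mathfrak g_1$ is symplectic. Hence $N$ has a unique irreducible smooth representation $\omega$ on which $U$ acts by $\theta$.

For a smooth representation $(\pi,V)$ let $J=V_{U,\theta}$ be the space of coinvariants. The *generalized Whittaker space* is
$$W=W_f(\pi)=\mathrm{Hom}_N(\omega,J),\qquad\text{so that}\quad J=\omega\otimes W.$$
The metaplectic cover of $L$ acts smoothly on $\omega$ and on $W$. It splits near the identity, and the germ of the splitting is unique. So small open subgroups of $L$ act on both spaces.

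Let $S=f+\ker\operatorname{ad}f^+$ be the Slodowy slice, and put $A=f+\mathfrak g_{\ge-1}$. The action map $N\times S\to A$ is an isomorphism of varieties, and $G\times S\to\mathfrak g$ is a submersion ([GG], Section 2). The maps $\rho(t)\xi=t^2\lambda(t)\cdot\xi$ preserve $A$, $S$ and each nilpotent orbit. They contract $A$ to $f$ as $t\to0$.

The words "for small $t$" mean "for all $t\in F^\times$ with $|t|$ sufficiently small".

**Theorem 1.** *To each $a\in C_c^\infty(S)$ are attached, for small $t$, endomorphisms $P_t(a)$ of $W$. They are functorial in the smooth representation $\pi$, and of finite rank if $\pi$ is admissible. Given $a,a'$, $r\in F^\times$ and a compact set of elements $l\in L$, we have for small $t$, independently of $\pi$,*

1. $P_t(a+a')=P_t(a)+P_t(a')$ *and* $P_t(aa')=P_t(a)P_t(a')$;
2. $P_{tr}(a)=P_t(a\circ\rho(r))$ *and* $l^{-1}P_t(a)l=P_t(a\circ l)$.

*Moreover, each $w\in W$ satisfies $P_t(a)w=a(f)w$ for small $t$.*

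Different choices in the construction give the same operators for small $t$.

Fix a compact open neighborhood $B$ of $f$ in $S$ with $\rho(\varpi)B\subset B$. Put $P_n=P_{\varpi^n}(1_B)$ and $W_n=P_nW$. By Theorem 1, for large $n$ the $P_n$ are commuting projections, and the spaces $W_n$ increase to $W$. For example, if $f=0$ and $B$ is a lattice, then $W=V$, and $P_n$ is the average over a congruence subgroup.

Now suppose that the triple lies in $\mathfrak m$, namely $s\in L$. Every nilpotent element of $\mathfrak m$ belongs to such a triple. Put
$$\Delta(s)=|\det(1-s\,|\,\mathfrak q_1)|^{1/2}\,|\det(1-s\,|\,\mathfrak q_{\ge2})|.$$

We need to normalize the action of $s$ on $W$. For a small lattice $\Gamma$ in $\mathfrak g_1$, $\mathfrak m_1$ or $\mathfrak q_1$, let $\varepsilon_\Gamma$ be the projection given by the mean of $\omega(e^X)$ over $X\in\Gamma$. The orthogonal sum $\mathfrak g_1=\mathfrak m_1\oplus\mathfrak q_1$ gives $\omega=\omega'\otimes\omega''$. On $J=\omega'\otimes\omega''\otimes W$ the element $s$ acts as $1\otimes I\otimes s_W$, where $I$ is unique up to a scalar. We fix $I$, and so $s_W$, by
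$$\operatorname{tr}(I\varepsilon_\Gamma\,|\,\omega'')=|\det(1-s\,|\,\mathfrak q_1)|^{-1/2}\quad\text{for all small lattices }\Gamma\subset\mathfrak q_1.\tag{1.2}$$
Lemma 5 shows that this is possible. If $\mathfrak g_1=0$, then $s_W$ is simply the operator induced by $\pi(s)$.

In general, the character formula for the Weil representation [T] says that the metaplectic operator satisfies (1.2) up to an eighth root of unity. So $s_W$ differs from the action of a metaplectic lift of $s$ by such a root.

Let $\mathcal O_f$ be the $M$-orbit of $f$. For a nilpotent $M$-orbit $\mathcal O$, the set $\mathcal O\cap S$ is empty or is a symplectic submanifold of $\mathcal O$, of dimension $d(\mathcal O)=\dim\mathcal O-\dim\mathcal O_f$. Its Liouville measure $\nu_{\mathcal O}$ is finite on compact subsets of $S$; see Lemma 7.

**Theorem 2.** *Let $\pi$ be admissible of finite length, $s\in L$ semisimple, and $a\in C_c^\infty(S)$. For small $t$, and for all $x$ in a neighborhood of $0$ in $\mathfrak l\cap\mathfrak m$ which is independent of $t$,*
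$$\operatorname{tr}\big(s_We^xP_t(a)\big)=\Delta(s)\sum_{\mathcal O}c_{\mathcal O}(\pi,s)\,|t|^{-d(\mathcal O)}\int_{\mathcal O\cap S}a(\zeta)\,\psi(t^{-2}\langle\zeta,x\rangle)\,d\nu_{\mathcal O}(\zeta).$$

**Corollary.** *For large $n$, $\operatorname{tr}(s_WP_n)$ is a polynomial in $q^n$. Denote its constant term by $\operatorname{Tr}(s|W)$. Then*
$$\operatorname{Tr}(s\,|\,W_f(\pi))=\Delta(s)\,c_{\mathcal O_f}(\pi,s).\tag{1.3}$$

(a) *If $W$ is finite dimensional, then $\operatorname{Tr}(s|W)=\operatorname{tr}s_W$.*

(b) *If $c_{\mathcal O}(\pi,s)=0$ for all $\mathcal O\neq\mathcal O_f$ with $f\in\overline{\mathcal O}$, then $\operatorname{Tr}(s|W)=\operatorname{tr}(s_WP_n)$ for large $n$.*

(c) *Let $2k$ bound the degree of the polynomial. If $s$ lies in a compact subgroup, then $\operatorname{Tr}(s|W)\prod_{i=1}^k(q^{2i}-1)$ is an algebraic integer. For $s=1$ it is a rational integer, and*
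$$c_{\mathcal O_f}(\pi,1)=\lim_n\dim W_n\quad\text{in }\mathbb Z_p.$$

*Proof.* Theorem 2 gives
$$\operatorname{tr}(s_WP_n)=\Delta(s)\sum_{\mathcal O}c_{\mathcal O}(\pi,s)\nu_{\mathcal O}(B)q^{nd(\mathcal O)}.$$
A nonempty $\mathcal O\cap S$ is stable under $\rho$, so it has $f$ in its closure. If $d(\mathcal O)=0$ it is discrete, hence equal to $\{f\}$. This proves (1.3) and (b). In case (a), $P_n=1$ for large $n$.

In (c), the degrees which occur do not depend on $B$ (see below), so we may take $B$ stable under $s$. Then $s_W$ preserves $W_n$, and its eigenvalues are roots of unity. Thus the numbers $\operatorname{tr}(s_WP_n)$ are algebraic integers. Apply to this sequence the operator $\prod_{i=1}^k(\mathsf S-q^{2i})$, where $\mathsf S$ is the shift in $n$. As each $d(\mathcal O)$ is even, this kills all terms except the constant one, and gives the integrality. The limit formula holds since $q^n\to0$ in $\mathbb Z_p$.

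To be precise about the degree: in (c) we take it to be the largest $d(\mathcal O)$ for which $c_{\mathcal O}(\pi,s)\nu_{\mathcal O}(B)\neq0$, disregarding any cancellation between orbits of equal dimension. This number is independent of $B$, since $\nu_{\mathcal O}(B)>0$ whenever $\mathcal O$ meets $S$. $\square$

We shall also use the following consequence of the case $s=1$. For a compact open $C\subset S$ put
$$h_C(z)=\sum_{\mathcal O}c_{\mathcal O}(\pi,1)\nu_{\mathcal O}(C)z^{d(\mathcal O)}.$$

**Lemma 1.** *The polynomial $h_C$ is zero if and only if $C\cap\mathrm{WF}(\pi)=\emptyset$. Hence $W\ne0$ if and only if $f\in\mathrm{WF}(\pi)$, and $\dim W<\infty$ if and only if $S\cap\mathrm{WF}(\pi)\subset\{f\}$.*

*Proof.* For small $t$, $h_C(|t|^{-1})$ is the rank of the projection $P_t(1_C)$. So $h_C=0$ implies $h_{C'}=0$ for every compact open $C'\subset C$. The measures $\nu_{\mathcal O}$ are carried by disjoint sets, and each is positive on the nonempty open subsets of $\mathcal O\cap S$. Hence $C$ meets no $\mathcal O$ with $c_{\mathcal O}(\pi,1)\ne0$. Since $G\times S\to\mathfrak g$ is open, it does not meet the closure of such an orbit. The converse is clear.

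For the remaining claims take $C=B$, and then $C=B\smallsetminus\rho(\varpi)B$. In the latter case $P_{\varpi^n}(1_C)=P_n-P_{n-1}$, and each point of $S\smallsetminus\{f\}$ is moved into $C$ by a power of $\rho(\varpi)$. $\square$

## 2. Basechange for U(r)

Let $E/F$ be a quadratic extension and $G=\mathrm{GL}(r,E)\rtimes\langle\sigma\rangle$, where $\sigma$ is the involution with fixed group the quasisplit $H=\mathrm U(r,E/F)$. On $\mathfrak h$ we use the restriction of $\langle\,,\rangle$. Let $\Pi$ be an admissible representation of $G$ which is irreducible on $\mathrm{GL}(r,E)$. Near $\sigma$, a basechange character identity has the form
$$\chi_\Pi(\sigma e^X)=\sum_im_i\,\chi_{\pi_i}(e^{2X})\qquad(X\in\mathfrak h\text{ regular, near }0),\tag{2.1}$$
with finitely many inequivalent irreducible representations $\pi_i$ of $H$. By [MW], II.2, $\mathrm{WF}(\Pi)$ is the closure of one orbit $\mathcal O_\Pi$, and $\dim W_f(\Pi)=1$ for $f\in\mathcal O_\Pi$.

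**Proposition 1.** *Assume (2.1). For every $p$ and every nilpotent $f\in\mathfrak h$,*
$$\operatorname{Tr}(\sigma\,|\,W_{2f}(\Pi))=\sum_im_i\operatorname{Tr}(1\,|\,W_f(\pi_i)).\tag{2.2}$$
*Suppose further that the $m_i$ are positive integers and $f\in\mathfrak h\cap\mathcal O_\Pi$. Then $W_f(\pi_i)\neq0$ for exactly one $i$, and for this $i$ we have $m_i=\dim W_f(\pi_i)=1$.*

*Proof.* Here $\sigma=-1$ on $\mathfrak q$, and $\mathfrak q\simeq\mathfrak h$ as $H$-modules. So $\Delta(\sigma)=|2|^{\dim\mathcal O_f/2}$. On the other hand $\widehat\mu_{\mathcal O}(2X)=|2|^{-\dim\mathcal O/2}\widehat\mu_{2\mathcal O}(X)$. Compare coefficients in (2.1) and use (1.3). The powers of $|2|$ cancel, and (2.2) follows.

Let the $m_i$ be positive integers. Take $f'$ in a maximal orbit of $\bigcup_i\mathrm{WF}(\pi_i)$. By Lemma 1 the spaces $W_{f'}(\pi_i)$ are finite dimensional and not all zero. By (2.2), $W_{2f'}(\Pi)\ne0$. Hence every $\mathrm{WF}(\pi_i)$ lies in $\overline{\mathcal O}_\Pi$.

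For $f\in\mathfrak h\cap\mathcal O_\Pi$ the slice at $f$ meets $\overline{\mathcal O}_\Pi$ only in $f$. So the right side of (2.2) is $\sum m_i\dim W_f(\pi_i)$. The left side is a root of unity, hence both sides equal $1$. $\square$

For $r=3$, $p\ne2$ and $f$ regular, this is the deduction made in [F], Section 2. The cancellation of the powers of $|2|$ confirms the suggestion made there about $p=2$.

## 3. Earlier results

At $s=1$ and for a maximal orbit, (1.3) is the theorem of Rodier [R] and Mœglin–Waldspurger [MW], extended to $p=2$ by Varma [V1]. Twisted versions for leading coefficients are due to Konno ([K], Theorem 4.1), Flicker [F] and Varma [V2]. For the regular orbit of $\mathrm U(r)$ and odd $p$, (1.3) is Proposition 4 of [F]. The computation in the Appendix of [F] shows that this is equivalent to the main theorem there.

For semisimple elements fixing a generic character of the unipotent radical of a minimal parabolic subgroup, a formula of type (a) is in the appendix of Beuzart-Plessis and Wan [BW]. A related computation for Speh representations is in [NNS], Section 5.

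Less was known about the lower orbits. The criterion for $W\ne0$ in Lemma 1 is due to Deng [D] for connected groups, and to [GGS] for $\mathrm{GL}(r)$. Barbasch and Moy [BM] determine the coefficients at $1$, in depth zero and under hypotheses on $p$, from a triangular system built on finite groups. For rationality of the coefficients at $1$ see [V1], and for their integrality on inner forms of $\mathrm{GL}(r)$ see [HV].

Three examples explain the form of the Corollary.

* A constant term cannot be replaced by a dimension. For the Steinberg representation of $\mathrm{GL}(2,F)$, $f=0$ and a suitable $B$, we have $\dim W_n=(q+1)q^{2n-1}-1$. The coefficient is $-1$.
* The projections are needed even for leading coefficients. If $s$ is regular, then $0$ is the only nilpotent orbit in $\mathfrak m$, while $W_0(\pi)=V$.
* The grading by $h$ cannot be replaced by an arbitrary grading as in [MW]. For $f=0$ the other gradings give Jacquet modules. These vanish for a cuspidal representation of $\mathrm{GL}(2,F)$, although $c_0(\pi,1)\ne0$.

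We do not treat fields of positive characteristic, and we give no explicit lower bound for $n$.

The idea of contracting by $\lambda$ comes from [R] and [MW]. The operators $Q_t(b)$ below are a simple case of Howe's Kirillov theory [H], used in the manner of the real symbol calculus of [NV]. For generic characters, stable integrals as in Lemma 3 are studied in [LM].

## 4. Rodier's method for an arbitrary orbit

We prove Theorem 1. We identify $g\in G$ with its Dirac measure, and write convolution as a product. Bounds on $t$ depend on the functions, lattices and compact sets involved, and not on $\pi$. We use the following standard fact.

$(*)$ A map from a lattice to itself, which differs from the identity by a map with small enough values and Lipschitz constant, is a measure preserving bijection and leaves a given test function unchanged.

For $b\in C_c^\infty(\mathfrak g)$ write $b=\int\check b(X)\psi_X\,dX$, where $\psi_X(\xi)=\psi(\langle\xi,X\rangle)$. For small $t$ define a measure on $G$ by
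$$Q_t(b)=\int_{\mathfrak g}\check b(X)\,e^{t^2X}\,dX.$$
For a graded lattice $\Lambda\subset\mathfrak g$, let $\Lambda^\perp$ be the dual lattice, $\Lambda^+=\Lambda\cap\mathfrak u$ and $\Lambda^-=\Lambda\cap\mathfrak g_{\le1}$. Let $\alpha_t^\pm$ be the mean of $\psi(-\langle f,X\rangle)e^{t^2X}$ over $X\in\Lambda^\pm$. Note that $\langle f,\Lambda^-\rangle=0$.

**Lemma 2.** *Let $g\in G$ and $X\in\mathfrak g$ range over compact sets. For small $t$, $Q_t(b)$ is locally constant and compactly supported, and*
$$Q_t(b)Q_t(b')=Q_t(bb'),\qquad g^{-1}Q_t(b)g=Q_t(b\circ g),$$
$$e^{t^2X}Q_t(b)=Q_t(b)e^{t^2X}=Q_t(\psi_Xb),$$
$$Q_t(1_{f+\Lambda^\perp})=\alpha_t^+\alpha_t^-=\alpha_t^-\alpha_t^+.\tag{4.1}$$

*Proof.* Choose lattices $\Lambda_2\subset\Lambda_1$ such that $\check b,\check b'$ are functions on $\Lambda_1/\Lambda_2$ and $X\in\Lambda_1$. On bounded sets the Campbell–Hausdorff formula gives $e^{t^2Y}e^{t^2Z}=\exp t^2(Y+Z+O(t^2))$. By $(*)$, for small $t$ the map $Y\mapsto e^{t^2Y}$ takes Haar measure on $\Lambda_1$ to Haar measure on the group $\exp(t^2\Lambda_1)$. It also induces an isomorphism
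$$\Lambda_1/\Lambda_2\to\exp(t^2\Lambda_1)/\exp(t^2\Lambda_2).$$
This gives the two product rules. The conjugation rule follows from the definition.

The left side of (4.1) is the mean of $\psi(-\langle f,Y\rangle)e^{t^2Y}$ over $\Lambda$. Apply $(*)$ to the change of variables $e^{t^2Y}=e^{t^2Y^+}e^{t^2Y^-}$, $Y^\pm\in\Lambda^\pm$, and to the one with the factors reversed. $\square$

Put $\theta_t(u)=\theta(\lambda(t)^{-1}u\lambda(t))$, so that $\theta_t(e^X)=\psi(t^{-2}\langle f,X\rangle)$. For a compact open $D\subset U$ put
$$E_t(D)=\int_D\theta_t(u)^{-1}u\,du,\qquad D_r=\lambda(r)^{-1}D\lambda(r).$$

**Lemma 3.** *Suppose that $1\notin D$, and that $\exp$ is defined on the graded lattice $\Lambda$. For small $r$ the following holds for all $|t|\le1$. If the test measures $\phi$ and $\phi'$ are respectively right and left invariant under $\exp(t^2\Lambda^-)$, then $\phi E_t(D_r)\phi'=0$.*

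*Proof.* No $u\in D$ fixes $f$. So there is a large graded lattice $\Lambda_1$ such that $\Omega=f+\Lambda_1^\perp$ is disjoint from $u\cdot\Omega$ for all $u\in D$.

Conjugation by $\lambda(r)$ turns our product into a multiple of $\phi_rE_{tr}(D)\phi'_r$. Here $\phi_r,\phi'_r$ are invariant, on the appropriate sides, under $\exp(t^2\lambda(r)\cdot\Lambda^-)$. All weights in $\Lambda^-$ are less than $2$. Hence for small $r$ this set contains $\exp((tr)^2\Lambda_1^-)$.

Form $\alpha^\pm_{tr}$ with the lattice $\Lambda_1$. For small $r$ we have $E_{tr}(D)=\alpha^+_{tr}E_{tr}(D)\alpha^+_{tr}$. So by (4.1),
$$\phi_rE_{tr}(D)\phi'_r=\phi_r\,Q_{tr}(1_\Omega)E_{tr}(D)Q_{tr}(1_\Omega)\,\phi'_r.$$
This is zero, since $Q_{tr}(1_\Omega)\,u\,Q_{tr}(1_\Omega)=0$ for $u\in D$ by Lemma 2. $\square$

Now let $D$ be a compact open neighborhood of $1$ in $U$. Apply Lemma 3 to differences of such neighborhoods. It shows that for a test measure $\phi$ and $v\in V$, the vector $\phi E_t(D_{\varpi^k})v$ is independent of $k$ for large $k$. It also shows that the limit is independent of $D$. We denote the limit by $\phi E_tv$. The bound on $k$ is uniform in $t$, as long as $\phi$ and $v$ are invariant under $\exp(t^2\Lambda)$ with $\Lambda$ fixed.

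Given $u\in U$ and $n\in N$, the sets $D_r$ are stable under translation by $u$ and conjugation by $n$ once $r$ is small. Conjugation by $L$ only changes $D$. Therefore
$$\phi E_tuv=\theta_t(u)\phi E_tv,\qquad\phi E_tgv=\phi gE_tv\quad(g\in LN).$$

Let $j:V\to J$ be the projection, and put $j_t=j\circ\lambda(t)^{-1}$. This identifies $J$ with $V_{U,\theta_t}$. For $g\in LN$ we have $j_tg=g_tj_t$, where $g_t=\lambda(t)^{-1}g\lambda(t)$. Define an endomorphism $T_t(b)$ of $J$ by
$$T_t(b)\,j_t(v)=j_t(Q_t(b)E_tv).$$
It has finite rank if $\pi$ is admissible. Let $g\in LN$ and $X\in\mathfrak g_1$ range over compact sets. By Lemma 2, for small $t$,
$$g_t^{-1}T_t(b)g_t=T_t(b\circ g),\qquad e^{tX}T_t(b)=T_t(b)e^{tX}=T_t(\psi_Xb).\tag{4.2}$$

Identify $U\backslash A$ with $\mathfrak g_1\times S$ by $(y,\zeta)\mapsto e^y\cdot\zeta$. For $\xi\in A$ put $b^\natural(\xi)=\int_Ub(u\cdot\xi)du$. Then $b\mapsto b^\natural$ maps $C_c^\infty(\mathfrak g)$ onto $C_c^\infty(\mathfrak g_1\times S)$.

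**Lemma 4.** *If $b^\natural=0$, then $T_t(b)=0$ for small $t$. If $b''=b^\natural b'$ on $A$, then for small $t$*
$$T_t(b)\,j_tQ_t(b')=j_tQ_t(b'').\tag{4.3}$$

*Proof.* Suppose first that $b$ vanishes on $A$. For $X$ in a lattice of $\mathfrak u$, Lemma 2 gives
$$j_tQ_t(b)=j_tQ_t\big(\psi(-\langle f,X\rangle)\psi_Xb\big).$$
Since $A=f+\mathfrak u^\perp$, the mean of $\psi(\langle\xi-f,X\rangle)$ over a large lattice vanishes on the support of $b$. So $j_tQ_t(b)=0$.

If $b^\natural=0$, then on $A\simeq U\times(U\backslash A)$ the function $b$ is a finite sum of functions $b_i\circ u_i-b_i$, with $u_i\in U$. As $U$ acts on $J$ by scalars, (4.2) and the previous paragraph give $T_t(b)=0$.

By Lemma 3 there are arbitrarily large sets $D$, independent of $t$, such that the left side of (4.3) equals
$$j_tQ_t(b)E_t(D)Q_t(b')=j_tQ_t\Big(b'\int_Db\circ u\,du\Big).$$
For large $D$ the function in parentheses agrees with $b''$ on $A$. $\square$

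*Proof of Theorem 1.* By Lemma 4 we may write $T_t[\beta]$ for $T_t(b)$, where $\beta=b^\natural$. By (4.3), $T_t[\beta]T_t[\beta']=T_t[\beta\beta']$.

Put $\delta=|\det(\lambda(r)|\mathfrak u)|$. Conjugation by $\lambda(r)^{-1}$ takes $Q_{tr}(b)$ to $Q_t(b\circ\rho(r))$, and $E_{tr}$ to $\delta E_t$. Also $\delta\,(b\circ\rho(r))^\natural=b^\natural\circ\rho(r)$. Hence $T_{tr}[\beta]=T_t[\beta\circ\rho(r)]$.

Choose a graded lattice $\Lambda$ such that $\beta$ is constant on $\Omega\cap A$, where $\Omega=f+\Lambda^\perp$. Given $v\in V$, the vector $\lambda(t)v$ is fixed by $\exp(t^2\Lambda^-)$ for small $t$. By (4.1), $j(v)=j_tQ_t(1_\Omega)\lambda(t)v$. So (4.3) gives $T_t[\beta]j(v)=\beta(f)j(v)$.

It remains to pass from $J$ to $W$. Let $\Gamma\subset\mathfrak g_1$ be a lattice, $\Gamma^*$ its dual under $\psi((\,,))$, and $T=T_t[1_\Gamma\otimes a]$. For $X\in\mathfrak g_1$ we have $\psi_X(ue^y\cdot\zeta)=\psi((X,y))$. By (4.2), $T$ commutes with $\exp(t^{-1}\Gamma)$, and $T=\varepsilon T\varepsilon$ with $\varepsilon=\varepsilon_{t\Gamma^*}$.

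The finite dimensional space $\varepsilon\omega$ is irreducible under $\exp(t^{-1}\Gamma)$, since $\varepsilon\omega(e^X)\varepsilon=0$ for $X\notin t^{-1}\Gamma$. So there is a unique $P_t(a)$ with
$$T_t[1_\Gamma\otimes a]=\varepsilon_{t\Gamma^*}\otimes P_t(a).\tag{4.4}$$
If $\Gamma_1\subset\Gamma$, multiplication by $\varepsilon_{t\Gamma_1^*}$ turns (4.4) into the same formula for $\Gamma_1$, by (4.2). Hence $P_t(a)$ is independent of $\Gamma$ for small $t$. Each assertion of Theorem 1 now follows from the corresponding property of $T_t$. $\square$

## 5. The twisted trace

We first justify the normalization (1.2).

**Lemma 5.** *Let $\gamma\in\mathrm{Sp}(\mathfrak q_1)$ have no fixed vector other than $0$. Let $I$ be an automorphism of the space $\omega''$ with $I\omega''(e^X)=\omega''(e^{\gamma X})I$. Then $\operatorname{tr}(I\varepsilon_\Gamma)$ is nonzero and independent of $\Gamma$, for all lattices $\Gamma$ inside a neighborhood of $0$. The neighborhood can be chosen locally uniformly in $\gamma$.*

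*Proof.* Consider the distribution $\tau(X)=\operatorname{tr}(\omega''(e^X)I)$ on $\mathfrak q_1$. It is nonzero, since $\omega''$ is irreducible and admissible. Conjugation by $\omega''(e^Y)$ shows that translation by $(1-\gamma)Y$ multiplies $\tau$ by an explicit character. As $1-\gamma$ is onto, this forces $\tau$ to be the function
$$\tau((1-\gamma)Y)=\tau(0)\,\psi\big(\tfrac12(Y,\gamma Y)\big).$$
It is constant near $0$, locally uniformly in $\gamma$. $\square$

Put $\mathfrak u_M=\mathfrak u\cap\mathfrak m$ and $U_M=\exp\mathfrak u_M$. Abbreviate $c_{\mathcal O}(\pi,s)$ to $c_{\mathcal O}$. Let $\ell_Z$ be the operator $\operatorname{ad}Z/(1-e^{-\operatorname{ad}Z})$ on $\mathfrak m$, and $\ell_Z^*$ its transpose.

**Lemma 6.** *There is an open neighborhood of $\mathfrak u_M$ in $\mathfrak m$ such that, for $Z$ in any given compact subset of it and for small $t$,*
$$\operatorname{tr}\pi(se^ZQ_t(b))=\sum_{\mathcal O}c_{\mathcal O}|t|^{-\dim\mathcal O}\int_{\mathcal O}\psi(t^{-2}\langle\xi,Z\rangle)\,b(\ell_Z^*\xi)\,d\mu_{\mathcal O}(\xi).$$

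*Proof.* The map $(Y,Z)\mapsto e^Yse^Ze^{-Y}$ from $\mathfrak q\times\mathfrak m$ to $G$ is a local isomorphism at $0$. Let $R$ be the resulting coordinate $Z$ near $s$. Then $\chi_\pi=\sum c_{\mathcal O}\widehat\mu_{\mathcal O}\circ R$ almost everywhere near $s$.

Let $Z$ be near $0$, and put $g=se^Z$. The derivative of $X\mapsto R(ge^X)$ at $0$ is $\ell_Z$ on $\mathfrak m$. It vanishes on $\mathfrak q$, because $R(e^Yge^{-Y})=Z$ and $(g^{-1}-1)\mathfrak q=\mathfrak q$. So on a lattice containing the support of $\check b$,
$$R(ge^{t^2X})=Z+t^2\ell_Z\big(X_{\mathfrak m}+O(t^2)\big).$$
By $(*)$, a change of variables removes the error term and leaves $\check b(X)dX$ unchanged. The trace is therefore
$$\sum c_{\mathcal O}\int\check b(X)\,\widehat\mu_{\mathcal O}(Z+t^2\ell_ZX_{\mathfrak m})\,dX=\sum c_{\mathcal O}\int_{\mathcal O}\psi(\langle\xi,Z\rangle)\,b(t^2\ell_Z^*\xi)\,d\mu_{\mathcal O}(\xi).$$
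Replace $\xi$ by $t^{-2}\xi$. This proves the formula on a neighborhood $\mathcal V$ of $0$ which does not depend on $b$.

The formula is equivariant under $M$. So it holds on the union of the sets $\lambda(r)\cdot\mathcal V$, and this union contains $\mathfrak u_M$. $\square$

The next lemma is an exact form of stationary phase. The slice theorem for $M$ gives $\mathcal O\cap A\simeq U_M\times\mathfrak m_1\times(\mathcal O\cap S)$. On this set put $d\xi=du\,dy\,d\nu_{\mathcal O}$. Here $du$ corresponds to the Haar measure $dZ$ on $\mathfrak u_M$, and $dy$ is selfdual.

**Lemma 7.** *The manifold $\mathcal O\cap S$ is symplectic, and $\nu_{\mathcal O}$ is finite on compact subsets of $S$. Let $\Phi\in C_c^\infty(\mathfrak u_M\times\mathfrak m)$. For small $t$, and $Z_0$ in a neighborhood of $0$ in $\mathfrak m$ independent of $t$,*
$$\int_{\mathfrak u_M}\int_{\mathcal O}\psi\big(t^{-2}\langle\xi-f,Z\rangle+t^{-2}\langle\xi,Z_0\rangle\big)\Phi(Z,\xi)\,d\mu_{\mathcal O}(\xi)\,dZ$$
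$$=|t|^{2\dim\mathfrak u_M}\int_{\mathcal O\cap A}\psi(t^{-2}\langle\xi,Z_0\rangle)\Phi(0,\xi)\,d\xi.$$

*Proof.* Define $\kappa:\mathfrak m\to\mathfrak u_M^*$ by $\kappa(\xi)=\langle\xi-f,\cdot\rangle$. Its fiber over $0$ is $A\cap\mathfrak m$. For $\xi$ in this fiber, $\operatorname{ad}\xi$ is injective on $\mathfrak u_M$. So $m\mapsto\kappa(m\cdot\xi)$ is a submersion at $1\in M$.

Let $d\eta$ on $\mathfrak u_M^*$ be dual to $dZ$. The tangent space to $\mathcal O\cap A$ at $\xi$ is the symplectic orthogonal of the isotropic space $[\mathfrak u_M,\xi]$. Hence the fiber measure $\mu_{\mathcal O}/d\eta$ on $\mathcal O\cap A$ is $du$ times the Liouville measure of the quotient $\mathfrak m_1\times(\mathcal O\cap S)$.

At $(0,\zeta)$ the two factors of this quotient are orthogonal, since $S-f\subset\mathfrak g_{\ge0}$ pairs trivially with $\mathfrak m_1$. On the first factor the form is $(\,,)$. So $\mathcal O\cap S$ is symplectic. By invariance under $N\cap M$, the fiber measure is $d\xi$ everywhere.

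We may assume that $\Phi=\phi\otimes1_\Omega$, with $\Omega$ a small ball in $\mathfrak m$. If $\Omega$ misses $A$, both sides vanish for small $t$. Otherwise the implicit function theorem gives an analytic map $m(\eta,\xi)\in M$, for $\xi\in\Omega$ and $\eta$ near $0$, with
$$m(0,\xi)=1,\qquad\kappa(m(\eta,\xi)\cdot\xi)=\kappa(\xi)+\eta.$$
By $(*)$, for small $\eta$ the map $\Psi_\eta(\xi)=m(\eta,\xi)\cdot\xi$ is a bijection of $\Omega$. It preserves each orbit. Its differential is
$$v\mapsto m\cdot\big(v+[m^{-1}\partial_vm,\xi]\big).$$
The map in parentheses is uniformly close to the identity of $\mathfrak m$, and it preserves $T_\xi\mathcal O=[\mathfrak m,\xi]$. Its determinant on that subspace is thus a unit. So $\Psi_\eta$ preserves $\mu_{\mathcal O}$, and carries the fiber measure over $0$ to the fiber measure over $\eta$. The fibers in $\Omega$ over small $\eta$ then have equal volumes. These are finite since $\mu_{\mathcal O}(\Omega)$ is, which proves the finiteness of $\nu_{\mathcal O}$.

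The left side of our formula is $\int\widehat\phi(t^{-2}\eta)K(\eta)d\eta$. Here $K(\eta)$ is the integral of $\psi(t^{-2}\langle\xi,Z_0\rangle)$ over the fiber of $\mathcal O\cap\Omega$ above $\eta$. Only $\eta=O(t^2)$ contribute, and for these $\Psi_\eta(\xi)-\xi=O(t^2)$. Hence $K(\eta)=K(0)$ if $Z_0$ is small. Fourier inversion now gives $|t|^{2\dim\mathfrak u_M}\phi(0)K(0)$. $\square$

**Proposition 2.** *Let $\beta\in C_c^\infty(\mathfrak g_1\times S)$. For small $t$, and $Z_0$ in a neighborhood of $0$ in $(\mathfrak l\cap\mathfrak m)\oplus\mathfrak m_1$ independent of $t$, the element $g=se^{Z_0}$ satisfies*
$$\operatorname{tr}(g_tT_t[\beta])=|\det(1-s|\mathfrak q_{\ge2})|\sum_{\mathcal O}c_{\mathcal O}|t|^{-d(\mathcal O)-\dim\mathfrak m_1}\int_{\mathfrak m_1}\int_{\mathcal O\cap S}\beta(y,\zeta)\,\psi(t^{-2}\langle e^y\cdot\zeta,Z_0\rangle)\,d\nu_{\mathcal O}\,dy.$$

*Proof.* Write $\beta=b^\natural$. The finite rank operator $gQ_t(b)E_t$ on $V$ factors through $j_t$, and induces $g_tT_t(b)$ on $J$. So the two have the same trace. The measure $gQ_t(b)$ is biinvariant under $\exp(t^2\Lambda)$, for a lattice $\Lambda$ independent of $t$ and of $Z_0$ near $0$. By Lemma 3,
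$$\operatorname{tr}(g_tT_t(b))=\int_D\theta_t(u)^{-1}\operatorname{tr}\pi(ugQ_t(b))\,du.\tag{5.1}$$
The compact open set $D$ is independent of $t$ and $Z_0$, and may be taken as large as we please.

Change variables by
$$ug=e^Yse^{Z_0+Z}e^{-Y},\qquad Y\in\mathfrak q_{\ge2},\quad Z\in\mathfrak u_M.$$
Let $x$ be the component of $Z_0$ in $\mathfrak l$. The component of $\log u$ in $\mathfrak g_i$ is
$$(1-se^x)\cdot Y_i+\frac{e^{\operatorname{ad}x}-1}{\operatorname{ad}x}Z_i,$$
plus terms depending only on the components of $Y,Z$ of lower degree. So for small $Z_0$ the change of variables is bijective, and $du=|\det(1-s|\mathfrak q_{\ge2})|\,dY\,dZ$. The preimage $D'$ of $D$ is compact open, and it does not vary with $Z_0$ near $0$.

The kernel of $\langle f,\cdot\rangle$ on $\mathfrak u$ is an ideal of $\mathfrak l+\mathfrak g_{\ge1}$, modulo which $\mathfrak u$ is central. It follows that $\theta_t(u)=\psi(t^{-2}\langle f,Z\rangle)$. It also follows that $\langle\xi,Z_0\rangle$ is a $U$-invariant function of $\xi\in A$. Finally,
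$$\operatorname{tr}\pi(ugQ_t(b))=\operatorname{tr}\pi\big(se^{Z_0+Z}Q_t(b\circ e^Y)\big).$$
Only finitely many functions $b\circ e^Y$ occur, so Lemma 6 applies uniformly. It expresses (5.1) as the sum over $\mathcal O$ of $|\det(1-s|\mathfrak q_{\ge2})|\,c_{\mathcal O}|t|^{-\dim\mathcal O}$ times the left side of Lemma 7, with
$$\Phi(Z,\xi)=\int_{\mathfrak q_{\ge2}}1_{D'}(Y,Z)\,b(e^Y\cdot\ell^*_{Z_0+Z}\xi)\,dY.$$
This test function does not vary with $Z_0$ near $0$.

The map $(Y,u)\mapsto e^Yu$ is a measure preserving homeomorphism $\mathfrak q_{\ge2}\times U_M\to U$. Since $A\simeq U\times\mathfrak g_1\times S$, the set of $Y$ for which $e^Y\cdot(A\cap\mathfrak m)$ meets the support of $b$ is bounded. So if $D$ was chosen large enough,
$$\int_{U_M}\Phi(0,ue^y\cdot\zeta)\,du=\beta(y,\zeta)\qquad(y\in\mathfrak m_1,\ \zeta\in S\cap\mathfrak m).$$
Now apply Lemma 7, and note that $\dim\mathcal O_f=2\dim\mathfrak u_M+\dim\mathfrak m_1$. $\square$

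*Proof of Theorem 2.* Fix a small lattice $\Gamma=\Gamma'\oplus\Gamma''$ in $\mathfrak m_1\oplus\mathfrak q_1$. In Proposition 2 take $\beta=1_\Gamma\otimes a$ and $Z_0=x+tX$. We take the mean of both sides over $X\in\Gamma'$.

On the left, $g_t=se^{x+X}$. We have $e^{x+X}=e^xe^{X'}u$, with $X'\in\mathfrak m_1$ and $u\in U$. As $x\to0$, the linear map $X\mapsto X'$ tends to the identity, and $u\to1$. So for small $x$ the mean of $g_t$ on $J$ is $se^x\varepsilon_{\Gamma'}$. By (4.4) the left side becomes
$$\operatorname{tr}\big((1\otimes I)\,\omega(e^x)\,(\varepsilon_{\Gamma'}\otimes\varepsilon_{t\Gamma''^*})\big)\cdot\operatorname{tr}\big(s_We^xP_t(a)\big).$$
By Lemma 5, with $\gamma=se^x$, we may replace $t\Gamma''^*$ by $\Gamma''$ in the first factor. For small $x$ we have $\omega(e^x)\varepsilon_\Gamma=\varepsilon_\Gamma$. The rank of $\varepsilon_{\Gamma'}$ on $\omega'$ is $\operatorname{vol}(\Gamma'^*)$. So by (1.2) the first factor is
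$$\operatorname{vol}(\Gamma'^*)\,|\det(1-s|\mathfrak q_1)|^{-1/2}.$$

On the right, the argument of $\psi$ is
$$t^{-2}\langle\zeta,x\rangle+\tfrac12t^{-2}\langle[y,[y,f]],x\rangle+t^{-1}(X,y).$$
The mean over $X$ confines $y$ to $t\Gamma'^*$, which lies in $\Gamma'$ for small $t$. There the middle term is in the kernel of $\psi$ for small $x$, independently of $t$. So the integral over $y$ gives $|t|^{\dim\mathfrak m_1}\operatorname{vol}(\Gamma'^*)$. Comparing the two sides, we obtain the theorem. $\square$

## 6. Appendix. The character of the Whittaker space

When $W$ has a character of its own, the projections can be removed from the statement. Call $W$ *admissible* if the fixed space of each small compact open subgroup $K\subset L$ is finite dimensional.

In this case the character $\chi_W$ restricts to a distribution $\chi_W(s_We^x)$ near $0$ in $\mathfrak l\cap\mathfrak m$. Its value at a test function $\phi$ is the trace of
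$$\int_K\int\phi(x)\,ks_We^xk^{-1}\,dx\,dk,\qquad\operatorname{vol}(K)=1.\tag{6.1}$$
This operator has finite rank, since $(k,x)\mapsto kse^xk^{-1}$ is a submersion.

**Theorem 3.** *Let $\pi$ be admissible of finite length. Then $W_f(\pi)$ is admissible if and only if*
$$S\cap\mathrm{WF}(\pi)\cap\mathfrak l^\perp\subset\{f\}.\tag{6.2}$$
*In that case, for each semisimple $s\in L$, we have an equality of distributions near $0$ in $\mathfrak l\cap\mathfrak m$:*
$$\chi_W(s_We^x)=\Delta(s)\sum_{\mathcal O}c_{\mathcal O}(\pi,s)\int_{\mathcal O\cap S}\psi(\langle\zeta,x\rangle)\,d\nu_{\mathcal O}(\zeta).$$
*The term of $\mathcal O$ is homogeneous of degree $-d(\mathcal O)/2$ under dilation by squares. In particular $\operatorname{Tr}(s|W)$ is the constant term of $\chi_W$ at $s_W$, and it is the value of $\chi_W$ if $\chi_W$ is constant near $s_W$.*

*Proof.* Put $C=B\smallsetminus\rho(\varpi)B$. Condition (6.2) says that $C\cap\mathrm{WF}(\pi)\cap\mathfrak l^\perp$ is empty. Fix a small lattice $\mathfrak k\subset\mathfrak l$, such that the $K_m=\exp(\varpi^{2m}\mathfrak k)$, $m\ge0$, are groups preserving $B$. By Theorem 1, for large $n_0$,
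$$W=W_{n_0}\oplus\bigoplus_{n>n_0}W^{(n)},\qquad W^{(n)}=P_{\varpi^n}(1_C)W.$$
The summands are finite dimensional and $K_0$-stable. Put
$$C_k=\{\zeta\in C:\ \psi(\varpi^{-2k}\langle\zeta,\mathfrak k\rangle)=1\}.$$
These compact open sets decrease to $C\cap\mathfrak l^\perp$. Average Theorem 2, with $s=1$ and $a=1_C$, over $x\in\varpi^{2m}\mathfrak k$. For large $n$ and all $m\ge0$ we get
$$\dim(W^{(n)})^{K_m}=h_{C_{n-m}}(q^n).$$

If (6.2) holds, then $C_k$ misses $\mathrm{WF}(\pi)$ for large $k$. Hence $W$ is admissible. Conversely, let $W$ be admissible. For large $k$ the polynomial $h_{C_k}$ vanishes at $q^{k+m}$ for $0\le m\le\dim\mathfrak g$. So it is zero, and Lemma 1 gives (6.2).

Assume (6.2). The projection $S\cap\mathrm{WF}(\pi)\to\mathfrak l^*$ is bounded away from $0$ on $C$, and $\rho(t)$ multiplies it by $t^2$. So it is proper. By (1.3) and Lemma 1, every $\mathcal O$ with $c_{\mathcal O}(\pi,s)\ne0$ lies in $\mathrm{WF}(\pi)$. Such an orbit is orthogonal to $\mathfrak l\cap\mathfrak q$. Therefore $\widehat\phi(\zeta)=\int\phi(x)\psi(\langle\zeta,x\rangle)dx$ has bounded support on $\mathcal O\cap S$.

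Take $K\subset K_0$. For large $n$, $P_n$ commutes with $K$ and is the identity on the image of (6.1). So the trace of (6.1) is $\int\phi(x)\operatorname{tr}(s_We^xP_n)dx$. Apply Theorem 2, and use that $\rho(t)$ multiplies $\nu_{\mathcal O}$ by $|t|^{d(\mathcal O)}$. The trace becomes
$$\Delta(s)\sum_{\mathcal O}c_{\mathcal O}(\pi,s)\int_{\mathcal O\cap\rho(\varpi)^{-n}B}\widehat\phi\,d\nu_{\mathcal O}.$$
Letting $n\to\infty$ gives the formula. The same scaling gives the homogeneity. $\square$

As an example take $G=\mathrm{GL}(2k,F)$, $f$ of Jordan type $(2^k)$, and $\pi$ with $\mathrm{WF}(\pi)=\{\xi:\xi^k=0\}$. The set $S\cap\mathfrak l^\perp$ consists of the block matrices $\left(\begin{smallmatrix}0&Y\\1&0\end{smallmatrix}\right)$. The equation $\xi^k=0$ forces $Y=0$ exactly when $k\le3$. So $W$ is an admissible representation of $\mathrm{GL}(k,F)$ exactly when $k\le3$. This agrees with the special role of $k=3$ found in [NNS] for Speh representations.

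### References

[BM] D. Barbasch, A. Moy, Local character expansions, *Ann. Sci. École Norm. Sup.* 30 (1997), 553–567.

[BW] R. Beuzart-Plessis, C. Wan, A local trace formula for the generalized Shalika model, arXiv:1801.06572.

[C] L. Clozel, Characters of non-connected, reductive $p$-adic groups, *Canad. J. Math.* 39 (1987), 149–167.

[D] T. Deng, Generalized Whittaker models and rational orbit closures for reductive groups, arXiv:2611.37361.

[F] Y. Flicker, Characters, genericity, and multiplicity one for U(3), arXiv, June 2006.

[GG] W. L. Gan, V. Ginzburg, Quantization of Slodowy slices, *Int. Math. Res. Not.* (2002), 243–255.

[GGS] R. Gomez, D. Gourevitch, S. Sahi, Generalized and degenerate Whittaker models, *Compositio Math.* 153 (2017), 223–256.

[HC] Harish-Chandra, *Admissible invariant distributions on reductive $p$-adic groups*, AMS Univ. Lecture Series 16 (1999).

[HV] G. Henniart, M.-F. Vignéras, Representations of $\mathrm{GL}_n(D)$ near the identity, arXiv:2305.06581.

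[H] R. Howe, Kirillov theory for compact $p$-adic groups, *Pacific J. Math.* 73 (1977), 365–381.

[K] T. Konno, Twisted endoscopy and the generic packet conjecture, *Israel J. Math.* 129 (2002), 253–289.

[LM] E. Lapid, Z. Mao, A conjecture on Whittaker–Fourier coefficients of cusp forms, *J. Number Theory* 146 (2015), 448–505.

[MW] C. Mœglin, J.-L. Waldspurger, Modèles de Whittaker dégénérés pour des groupes $p$-adiques, *Math. Z.* 196 (1987), 427–452.

[NNS] S. Nadimpalli, P. Narayanan, M. Sheth, Twisted Jacquet modules of Speh representations of $\mathrm{GL}_2(D)$: the cubic case, arXiv:2612.21050.

[NV] P. Nelson, A. Venkatesh, The orbit method and analysis of automorphic forms, *Acta Math.* 226 (2021), 1–209.

[Ra] R. Ranga Rao, Orbital integrals in reductive groups, *Ann. of Math.* 96 (1972), 505–510.

[R] F. Rodier, Modèle de Whittaker et caractères de représentations, Springer Lecture Notes 466 (1975), 151–171.

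[T] T. Thomas, Weil representation and transfer factor, *Algebra Number Theory* 7 (2013), 1535–1570.

[V1] S. Varma, On a result of Moeglin and Waldspurger in residual characteristic 2, *Math. Z.* 277 (2014), 1027–1048.

[V2] S. Varma, On descent and the generic packet conjecture, *Forum Math.* 29 (2017), 111–155.
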